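\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\om{\omega}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\bpa{\bar\partial}
\def\w{\wedge}
\def\dl{d^\Lambda}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\CP{\mathbb{CP}}
\def\Int{\operatorname{int}}

\begin{document}

\title{\bf Symplectic Hypersurfaces and the Lefschetz Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer the symplectic isotopy problem for hypersurfaces of $\CP^n$ in the negative for every $n\geq 3$. Each finitely presented group is the fundamental group of a smooth symplectic hypersurface of $\CP^n$, and each finite connected complex of dimension less than $n$ is a homotopy retract of one. Every large even degree contains infinitely many isotopy classes, and for $n\geq 4$ infinitely many homotopy types. The results on retracts and on isotopy classes hold in all closed integral symplectic manifolds of dimension at least six. They come from a version of Donaldson's theorem that completes a given Liouville hypersurface to a closed one.
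\end{abstract}

\tableofcontents

\section{Introduction}

Much of the topology of projective manifolds follows from two theorems of Lefschetz, and the two have fared differently in symplectic geometry. The hard Lefschetz theorem says that on a K\"ahler manifold $(M,\om)$ of dimension $2m$ the maps
$$L^{m-j}: H^j(M;\R)\to H^{2m-j}(M;\R)\,,\qquad L=[\om]\w\,\cdot\;,$$
are isomorphisms. It fails on many symplectic manifolds, and by the work of Mathieu \cite{Mathieu} and Merkulov \cite{Merkulov} symplectic Hodge theory for de Rham cohomology fails with it. Tseng and Yau \cite{TY} constructed a cohomology $H^*_{d+\dl}(M)$ that always has a Hodge theory, and whose natural map to de Rham cohomology is an isomorphism exactly when hard Lefschetz holds.

The hyperplane theorem says that a smooth ample hypersurface $D\subset X$, with $\dim_\C X=n$, has the homotopy and homology groups of $X$ in degrees up to $n-2$. This theorem does have a symplectic counterpart. Donaldson \cite{Donaldson} found, in any closed integral symplectic manifold, symplectic hypersurfaces of every large degree that satisfy it. Auroux \cite{Auroux} showed that they are unique up to isotopy, and Giroux \cite{Giroux} that their complements can be taken to be Weinstein.

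These results concern hypersurfaces produced by one particular method. About arbitrary symplectic hypersurfaces, even of $\CP^n$, little is known. In high codimension there is nothing to expect, since every closed integral symplectic manifold embeds in some projective space \cite{Tischler,PDR}. But Gromov's $h$-principle for embeddings of closed manifolds stops at real codimension four, and in codimension two there is evidence of rigidity. The symplectic isotopy problem asks whether a smooth symplectic hypersurface of $\CP^n$ is always isotopic to a complex one. For $n=2$ the answer is yes in degrees one and two by Gromov \cite{Gromov85}, and up to degree $17$ by Siebert and Tian \cite{ST}. Nonstandard hypersurfaces have been found in other ambient spaces. Among them are the infinite families of Fintushel and Stern \cite{FS} and of Smith \cite{Smith} in certain four-manifolds, and Auroux's disconnected hyperplane sections of the four-torus, described in \cite{Giroux}. These depend on special features of the ambient manifold, and we know of no earlier smooth example in a projective space. Could it be, then, that the symplectic hypersurfaces of $\CP^n$ are all K\"ahler, and inherit both Lefschetz theorems?

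We show here that for $n\geq 3$ they inherit neither. Let $X$ be any closed connected integral symplectic manifold of dimension $2n\geq 6$, and let $Q$ be any finite connected complex of dimension at most $n-1$. We prove in Theorem \ref{main} that in every large degree there is a connected symplectic hypersurface $D\subset X$ having $Q$ as a homotopy retract, with
\begin{align*}
\pi_1(D)&\cong \pi_1(X)*\pi_1(Q)\,,\\
H_j(D)&\cong H_j(X)\oplus \tilde H_j(Q)\oplus \tilde H_{j-1}(Q)\,,\qquad j\leq n-2\,.
\end{align*}
In particular, Gompf's theorem \cite{Gompf95} that every finitely presented group is the fundamental group of a closed symplectic four-manifold remains true if the four-manifold is required to be a symplectic hypersurface of $\CP^3$. The classes coming from $Q$ are annihilated by $L$. So hard Lefschetz fails on these hypersurfaces, and the Tseng--Yau cohomology can exceed de Rham cohomology by an arbitrarily large amount.

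Fixing the degree does not restore even finiteness. For every large even $k$, we find in Theorem \ref{knot} a single symplectic manifold with infinitely many embeddings in $X$ as a symplectic hypersurface of degree $k$, no two of which are related by a homeomorphism of $X$. In $\CP^n$ with $n\geq 4$ this leads to infinitely many homotopy types in degree $k$. Table \ref{tab} summarizes the situation in projective space.

\begin{table}[t]
\centering
{\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
 & Complex & Symplectic\\
\hline
Fundamental group & trivial & any finitely presented group\\
Hard Lefschetz & holds & can fail in all degrees $1,\ldots,n-2$\\
Complement & Stein & need not be Weinstein\\
Isotopy classes in degree $k$ & one & infinitely many\\
Homotopy types in degree $k$ & one & infinitely many, if $n\geq 4$
\end{tabular}}
\caption{Smooth hypersurfaces of $\CP^n$ for $n\geq 3$. In the last two rows $k$ is large and even.\label{tab}}
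\end{table}

Our main tool is a form of Donaldson's theorem for manifolds with concave boundary. It prescribes the hypersurface near the boundary, where it may also be required to be empty, and it includes a hyperplane theorem. Near a concave boundary the prequantum bundle has an exactly holomorphic section that grows exponentially towards the boundary. We add this to a Donaldson section, and control the sum with Mohsen's transversality theorem for real submanifolds \cite{Mohsen}. Hypersurfaces meeting a contact boundary were studied earlier by Presas \cite{Presas}, following \cite{IMP}. Surfaces with prescribed boundary in four-dimensional caps are the subject of the work of Etnyre and Golla \cite{EG}.

The theorem is applied twice. The first application is to a cap with overtwisted boundary, supplied by the $h$-principle of Eliashberg and Murphy \cite{EMu}. There the hypersurface avoids the boundary, much as a general hyperplane avoids an isolated singular point in the construction of Godeaux and Serre. Removing a divisor from it leaves a Liouville domain that carries the topology of $Q$. It is in general not Weinstein, a phenomenon discovered by McDuff \cite{McDuff}. Being open, this domain embeds in $\C^n$ in codimension two by a theorem of Gromov. The usefulness of that theorem for Liouville domains is familiar from the work of Eliashberg, Ogawa and Yoshiyasu \cite{EOY}. We then shrink the domain into a Darboux ball of $X$, and the second application closes it up.

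The paper is arranged in the following way. Section 2 fixes conventions and states the results that we quote. Section 3 constructs hypersurfaces in caps and proves the completion theorem. Section 4 builds the hypersurfaces with prescribed topology and examines their symplectic cohomology. Section 5 treats the infinite families of fixed degree. In Section 6 we compare with complex geometry and point out what the method leaves open.

\section{Preliminaries}

Here we collect the definitions, and the results from the literature on which the later sections rely.

A map is called $j$-connected if it is bijective on $\pi_i$ for $i<j$ and surjective on $\pi_j$. Attaching cells of dimension greater than $j$ gives a $j$-connected inclusion, and a homotopy pushout of a $j$-connected map is $j$-connected. Homology has integer coefficients unless others are shown.

\subsection{Hypersurfaces and caps}

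A {\it prequantization} of a symplectic manifold $(X,\om)$ is a Hermitian line bundle $E$ with a unitary connection of curvature $-2\pi i\,\om$. We call $X$ {\it integral} if it has one, and we then fix it. For $\CP^n$ we take $E=\mathcal O(1)$.

A {\it symplectic hypersurface} is a smooth embedded symplectic submanifold of real codimension two. A section of a line bundle {\it cuts out} such a hypersurface if it vanishes transversally, exactly along the hypersurface, and its derivative preserves the orientation of the symplectic normal planes. A closed hypersurface has {\it degree} $k$ if it is Poincar\'e dual to $c_1(E^k)$. If $J$ is a compatible almost complex structure and
\begin{equation}\label{crit}
|\bpa s|<|\pa s|
\end{equation}
at every zero of a section $s$, then $s$ cuts out a symplectic hypersurface \cite[\S 1]{Donaldson}.

The Liouville field of a primitive $\la$ of $\om$ is the vector field $Z$ with $i_Z\om=\la$. A {\it Liouville domain} is a compact manifold with such a primitive, for which $Z$ points outwards along the boundary. We shall also need the opposite behavior.

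\begin{dfn}\label{cap}
A {\it cap} is a compact symplectic manifold $C$ with a prequantization $E$ and a unit section $e$ of $E$ near $Y=\pa C$, such that
$$\nabla e=-2\pi i\,\la\otimes e$$
and the Liouville field of $\la$ points into $C$ along $Y$. Thus $\xi=\ker\la|_Y$ is a contact structure.

A {\it boundary datum} is a smooth function $g:Y\to\C$ having $0$ as a regular value, such that $K=g^{-1}(0)$ is a contact submanifold and $dg$ preserves orientation on the symplectic complement $N$ of $\xi_K=\xi\cap TK$ in $\xi$. The case $g=1$, with $K$ empty, is allowed. We extend $g$ to a collar of $Y$ so that it is constant along the Liouville flow.
\end{dfn}

\subsection{Quantitative transversality}

Let $M$ be a symplectic manifold, not necessarily compact, with a compatible $J$ and a prequantization $E$. When dealing with sections of $E^k$, we measure all lengths and norms in the rescaled metric $k\,\om(\cdot,J\cdot)$ unless we say otherwise. The letter $c$ stands for positive constants independent of $k$. A sequence of sections $s$ of $E^k$ is {\it asymptotically holomorphic} if
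\begin{equation}\label{ah}
|s|+|\nabla s|+|\nabla^2 s|\leq c\,,\qquad |\bpa s|+|\nabla\bpa s|\leq c\,k^{-1/2}\,.
\end{equation}
A section is {\it $\eta$-transverse along} a submanifold $T$ at $x\in T$ if either $|s(x)|\geq\eta$, or the restriction of $\ell\circ\nabla s$ to $T_xT$ has norm at least $\eta$ for every real linear functional $\ell$ of norm one on the fiber $E^k_x$.

The following theorem of Mohsen \cite{Mohsen} extends those of Donaldson and Auroux to arbitrary real submanifolds.

\begin{thm}\label{mohsen}
Let $T\subset M$ be a compact submanifold without boundary, let $s$ be an asymptotically holomorphic sequence, and let $\eps>0$. There are $\eta>0$ and an asymptotically holomorphic sequence $s'$ with $|s'-s|+|\nabla(s'-s)|\leq\eps$ such that, for all large $k$, $s'$ is $\eta$-transverse along $T$ at every point of $T$.
\end{thm}

\begin{cor}\label{several}
Let $M_1\subset M$ be a compact subset, and let $T_1,\ldots,T_l$ be compact submanifolds without boundary. For some $\eta>0$ there is an asymptotically holomorphic sequence which, for large $k$, is $\eta$-transverse along each $T_i$, and $\eta$-transverse along $M$ at the points of $M_1$.
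\end{cor}

\begin{proof}
Choose a compact domain $M_2$ containing $M_1$ in its interior. Let $T\subset M\times\C$ be the boundary of $M_2\times[0,1]$, with its corners smoothed away from $M_1\times\{0\}$. Apply Theorem \ref{mohsen} to $T$ and the zero section, and restrict the result to $M\times\{0\}$. This gives transversality on $M_1$. Then apply the theorem to $T_1,\ldots,T_l$ in turn, each time taking $\eps$ less than half of the transversality constant already obtained.
\end{proof}

We shall use transversality through the next observation, which is also taken from \cite{Mohsen}.

\begin{lem}\label{levi}
Suppose that $s$ is $\eta$-transverse along $T$ at $x$ and that $|s(x)|<\eta$. Then every hyperplane $F\subset T_xT$ contains a unit vector $v$ with $|\nabla_v s|\geq\eta$.
\end{lem}

\begin{proof}
Let $u\in T_xT$ be a unit normal to $F$, and choose $\ell$ with $\ell(\nabla_u s)=0$. Then $\ell\circ\nabla s$ has the same norm on $F$ as on $T_xT$.
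\end{proof}

\subsection{Two $h$-principles}

The first is \cite[Theorem 1.1]{EMu}, combined with the existence of an overtwisted contact structure in each almost contact homotopy class \cite{BEM}.

\begin{thm}[Eliashberg--Murphy]\label{em}
Let $W$ be a compact connected cobordism of dimension $2n\geq 6$ with nonempty ends $\pa_\pm W$. Let $\om_0$ be a nondegenerate two-form on $W$ that equals $d\la_0$ near $\pa_+W$, where the Liouville field of $\la_0$ points outwards. Then there is a one-form $\la_W$ on $W$ such that
\begin{itemize}
\item[{\rm(i)}] $d\la_W$ is symplectic and homotopic to $\om_0$ through nondegenerate forms;
\item[{\rm(ii)}] the Liouville field of $\la_W$ points inwards along $\pa_-W$ and outwards along $\pa_+W$;
\item[{\rm(iii)}] $\la_W$ and $\la_0$ induce the same cooriented contact structure on $\pa_+W$.
\end{itemize}
\end{thm}

The second is the open case of Gromov's theorem on symplectic embeddings; see \cite{PDR} and \cite[Theorem 12.1.1]{EM}. Unlike the closed case, it is valid in codimension two.

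\begin{thm}[Gromov]\label{gromov}
Let $(S,\om_S)$ be a connected open symplectic manifold, and let $(X,\om)$ be symplectic with $\dim X\geq\dim S+2$. Let $f:S\to X$ be an embedding with $f^*[\om]=[\om_S]$. Suppose that $df$ is homotopic, through injective bundle maps covering $f$, to a bundle map that pulls $\om$ back to $\om_S$. Then $f$ is isotopic to an embedding $f_1$ with $f_1^*\om=\om_S$.
\end{thm}

We need this only for compact domains in $S$.

\section{Hypersurfaces in caps}

Throughout this section, $C$ is a cap of dimension $2n\geq 4$ and $g$ is a boundary datum. We first write down a section of $E^k$ near $\pa C$ with the required zero set. We then add a Donaldson section to it and study the zeros and critical points of the sum.

\subsection{A section near the boundary}

We begin by adjusting the contact form. The Liouville flow gives a collar $[0,t_0]\times Y$ on which $\la=e^t\alpha_0$. Let $R_0$ be the Reeb field of $\alpha_0$. The Reeb field of $e^f\alpha_0$ is $e^{-f}(R_0+V)$, where $V\in\xi$ is determined by $i_Vd\alpha_0|_\xi=df|_\xi$.

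Along $K$ we have $TY=TK\oplus N$. Choose $f$ to vanish on $K$, with $df|_N$ such that $-V$ is the $N$-component of $R_0$. Only the one-jet of $f$ along $K$ is prescribed, so we may take $|f|<t_0/4$. Put $\alpha=e^{f+t_0/2}\alpha_0$ and $r=e^{t-f-t_0/2}$. Then
$$\la=r\alpha\,,\qquad \om=dr\w\alpha+r\,d\alpha\,,$$
and the Reeb field $R$ of $\alpha$ is tangent to $K$. For some $\delta>0$, the collar contains $\{|r-1|\leq 3\delta\}$ in its interior.

Choose a compatible $J$ on $C$ as follows. On the collar, $J\pa_r=R$, and $J$ preserves $\xi$ and is independent of $r$. Along $K$, it preserves $\xi_K$ and $N$ and makes $dg|_N$ complex linear. The tangent space of the cylinder $A=\{g=0\}$ is spanned by $\pa_r$, $R$ and $\xi_K$, so it is complex. Hence $\bpa g=0$ along $A$. Since $g$ vanishes transversally, in the unscaled metric we have
\begin{equation}\label{dbarg}
|\bpa g|\leq c\,|g|\,.
\end{equation}

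Now let $\phi=\pi(r^2-1)$. From $dr\circ J=-\alpha$ we get $d\phi\circ J=-2\pi\la$. The section $\sigma=\exp(-k\phi)\,e^{\otimes k}$ therefore satisfies
$$\nabla\sigma=-k\,(d\phi-i\,d\phi\circ J)\otimes\sigma=-2k\,\pa\phi\otimes\sigma\,,$$
and is exactly holomorphic. Note that $\pa\phi$ vanishes on $\xi$. We set
$$s_0=g\,\sigma\,,\qquad \mu=|\sigma|\,\big(k^{-1/2}+k^{1/2}|g|\big)\,.$$
The function $\mu$ measures the size of $\nabla s_0$.

\begin{lem}\label{s0}
For large $k$, the following hold on the collar:
$$|s_0|\leq k^{-1/2}\mu\,,\qquad c^{-1}\mu\leq|\pa s_0|\leq c\,\mu\,,\qquad |\bpa s_0|+|\nabla\bpa s_0|\leq c\,k^{-1/2}\mu\,.$$
\end{lem}

\begin{proof}
The first inequality is clear. For the others we use
$$\pa s_0=(\pa g-2kg\,\pa\phi)\otimes\sigma\,,\qquad \bpa s_0=\bpa g\otimes\sigma\,.$$
Near $A$ the forms $\pa g$ and $\pa\phi$ are linearly independent, because $\pa g$ is nonzero on $\xi$. Outside a neighborhood of $A$, $|g|$ is bounded below. In both regions the unscaled norm of $\pa g-2kg\,\pa\phi$ is thus comparable to $1+k|g|$ for large $k$. Rescaling multiplies the norm of a one-form by $k^{-1/2}$, and the second estimate follows.

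By \eqref{dbarg}, $|\bpa s_0|\leq c\,k^{-1/2}|g||\sigma|$. Also
$$\nabla\bpa s_0=(\nabla\bpa g-2k\,\pa\phi\otimes\bpa g)\otimes\sigma$$
has rescaled norm at most $c\,k^{-1}(1+k|g|)|\sigma|=c\,k^{-1/2}\mu$.
\end{proof}

\subsection{Adding a Donaldson section}

Let $C_1$ be the complement in $C$ of the part $\{r<1-2\delta\}$ of the collar. Put $Y_1=\{r=1\}$ and $K_1=A\cap Y_1$. Corollary \ref{several}, applied to the interior of $C$, gives an asymptotically holomorphic sequence $s_1$ that is $\eta$-transverse on $C_1$, along $Y_1$ and along $K_1$. Define
\begin{equation}\label{sdef}
s=\chi_0\,s_0+\chi_1\,s_1\,.
\end{equation}
Here $\chi_0$ and $\chi_1$ are fixed cutoff functions of $r$. The first is $1$ for $r\leq1+\delta$, and is $0$ for $r\geq1+2\delta$ and outside the collar. The second is $0$ for $r\leq1-2\delta$, and is $1$ for $r\geq1-\delta$ and outside the collar. The sequence $\chi_1s_1$ still satisfies \eqref{ah}.

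The section $s$ is not bounded as $k$ grows, and the derivatives of its two terms could cancel where they have the same size. Transversality along $Y_1$ and $K_1$ is what prevents this.

\begin{prop}\label{dich}
For large $k$, at each point of $C$ at least one of the following holds:
\begin{itemize}
\item[{\rm(I)}] $|\bpa s|<|\pa s|$;
\item[{\rm(II)}] $|s|\geq\eta/4$ and $|\bpa s|+|\nabla\bpa s|\leq c\,k^{-1/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Outside the part $\{r\leq1+\delta\}$ of the collar, $s-s_1$ and its first two derivatives are exponentially small. There the statement follows from \eqref{ah} and the transversality of $s_1$. So let $x$ be a point with $r\leq1+\delta$, where $s=s_0+\chi_1s_1$. By Lemma \ref{s0},
$$|\pa s|\geq c^{-1}\mu-c\,,\qquad |\bpa s|\leq c\,k^{-1/2}(\mu+1)\,.$$
Hence there is a constant $\mu_1$ such that (I) holds whenever $\mu\geq\mu_1$. For large $k$ this covers all of $\{r\leq1-\delta\}$.

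Assume from now on that $\mu(x)\leq\mu_1$. Then $s=s_0+s_1$ near $x$, and at $x$
$$|s_0|\leq\mu_1k^{-1/2}\,,\qquad |\bpa s|+|\nabla\bpa s|\leq c\,k^{-1/2}\,.$$
If $|s_1(x)|\geq\eta/2$, then (II) holds. Suppose that $|s_1(x)|<\eta/2$. It is enough to find a unit vector $v$ at $x$ with $|\nabla_vs|\geq\eta/2$, for then (I) holds.

Fix a constant $\mu_0>0$ so small that $|\nabla s_0|\leq\eta/2$ wherever $\mu\leq\mu_0$. If $\mu(x)\leq\mu_0$, the vector $v$ is given by the transversality of $s_1$ on $C_1$.

There remains the range $\mu_0\leq\mu(x)\leq\mu_1$. Here
$$c^{-1}k^{-1/2}\leq|\sigma(x)|\leq c\,k^{1/2}\,,$$
so that $|r-1|\leq c\,k^{-1}\log k$. The rescaled distance from $x$ to $Y_1$ is therefore at most $c\,k^{-1/2}\log k$, and tends to zero. We distinguish two cases.

{\it Case 1: $|g(x)|\geq k^{-3/4}$.} Let $x'$ be the point of $Y_1$ closest to $x$. Then $|s_1(x')|<\eta$ for large $k$. By Lemma \ref{levi} there is a unit vector $v'\in\xi_{x'}$ with $|\nabla_{v'}s_1|\geq\eta$. Since $\nabla^2s_1$ is bounded, there is a unit vector $v\in\xi_x$ with $|\nabla_vs_1|\geq\eta-o(1)$. On the other hand $\pa\phi(v)=0$, so
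$$|\nabla_vs_0|=|dg(v)|\,|\sigma|\leq c\,k^{-1/2}\,\frac{\mu_1}{k^{1/2}|g|}\leq c\,k^{-1/4}\,.$$
Thus $|\nabla_vs|\geq\eta-o(1)$.

{\it Case 2: $|g(x)|<k^{-3/4}$.} Now the rescaled distance from $x$ to $K_1$ is at most $c\,k^{-1/4}$. Near $A$, the spaces $F=\xi\cap\ker dg$ form a smooth distribution that equals $\xi_K$ along $K_1$. As $\xi_K$ is a hyperplane in $TK_1$, the argument of Case 1 gives a unit vector $v\in F_x$ with $|\nabla_vs_1|\geq\eta-o(1)$. Both $dg$ and $\pa\phi$ vanish on $F$, so $\nabla_vs_0=0$. Again $|\nabla_vs|\geq\eta-o(1)$.

All the error terms are uniform in $x$, and the proposition follows.
\end{proof}

\subsection{The hyperplane theorem for caps}

\begin{thm}\label{capthm}
Let $C$ be a cap of dimension $2n\geq4$ with a boundary datum $g$. For all large $k$ there is a section $s$ of $E^k$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] Near $\pa C$, $s$ is a positive function times $g\,e^{\otimes k}$.
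\item[{\rm(ii)}] $s$ cuts out a symplectic hypersurface $D_C$, with boundary $K$.
\item[{\rm(iii)}] Up to homotopy, $C$ is obtained from $D_C$ by attaching cells of dimension at least $n$. If $k$ is even, the same is true of the branched double cover $\tilde C=\{v\in E^{k/2}:v^2=s\}$.
\item[{\rm(iv)}] If a closed symplectic hypersurface $H\subset\Int C$ is given in advance, we may also require that $s|_H$ cut out a symplectic hypersurface of $H$, whose inclusion in $H$ is $(n-2)$-connected.
\end{itemize}
\end{thm}

\begin{proof}
Take $s$ as in \eqref{sdef}. Then (i) is clear. At a zero of $s$, alternative (I) of Proposition \ref{dich} must hold, so (ii) follows from \eqref{crit}.

For (iii) we follow Donaldson's Morse-theoretic argument, using $\psi=\log|s|$ on $C\setminus D_C$. Put $\theta=\nabla s/s$ and $b=\bpa s/s$. Then $\operatorname{Re}\theta=d\psi$, the $(0,1)$-part of $\theta$ is $b$, and $d\theta=-2\pi ik\,\om$. The first two facts give $\theta=2\,\pa\psi+b-\bar b$. Taking imaginary parts and differentiating,
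\begin{equation}\label{ddc}
-d(d\psi\circ J)=-2\pi k\,\om-2\operatorname{Im}db\,.
\end{equation}
At a critical point of $\psi$ the form $\theta$ is purely imaginary, so $|\pa s|=|\bpa s|$. Thus (I) fails there and (II) holds. It follows that $\theta$, $b$ and
$$db=s^{-1}d^\nabla\bpa s-\theta\w b$$
all have norm at most $c\,k^{-1/2}$ at that point. Evaluating \eqref{ddc} on $(v,Jv)$ for a unit vector $v$, we find
$$\operatorname{Hess}\psi\,(v,v)+\operatorname{Hess}\psi\,(Jv,Jv)=-2\pi+O(k^{-1/2})<0\,.$$
A subspace on which the Hessian is nonnegative therefore contains no complex line, and has dimension at most $n$. So the Hessian has at least $n$ negative eigenvalues.

There are no critical points near $D_C$, since (I) is an open condition. Near $\pa C$ we have $\psi=\log|g|-k\phi$, so $\pa_r\psi<0$. The critical set is thus a compact subset of $\Int C\setminus D_C$. After a $C^2$-small perturbation near this set, $\psi$ is a Morse function with all indices at least $n$. It has a descending gradient-like field that equals $\pa_r$ near $\pa C$. This field points inwards, so its forward flow never leaves $C$. Consequently the sublevel sets of $\psi$ change only at critical points, by attaching cells of dimension at least $n$. For large $a$, the set $D_C\cup\{\psi\leq-a\}$ is a tubular neighborhood of $D_C$. This proves (iii) for $C$. For $\tilde C$, we pull back the function and the vector field by the unbranched covering $\tilde C\setminus D_C\to C\setminus D_C$.

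For (iv), choose the collar disjoint from $H$, choose $J$ to preserve $TH$, and take $s_1$ to be $\eta$-transverse along $H$ as well. Then $s|_H=s_1|_H$ satisfies (I) or (II) at every point of the closed manifold $H$. The arguments just given apply to it, with $n-1$ in place of $n$.
\end{proof}

The complement of a Liouville domain is a cap. This gives the completion theorem announced in the Introduction.

\begin{thm}\label{complete}
Let $X$ be a closed integral symplectic manifold of dimension $2n\geq4$. Let $(\Omega,\la)\subset X$ be a Liouville domain of codimension zero, near which $E$ has a unit section $e$ with $\nabla e=-2\pi i\la\otimes e$. Put $C=X\setminus\Int\Omega$. Let $g$ be a complex function near $\Omega$ that cuts out a symplectic hypersurface, to which the Liouville field is tangent near $\pa\Omega$, and let $S=g^{-1}(0)\cap\Omega$.

Then for all large $k$ there is a hypersurface $D_C\subset C$ as in Theorem \ref{capthm} such that
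$$D=S\cup D_C$$
is a closed symplectic hypersurface of degree $k$. It is cut out by a section of $E^k$ equal to $g\,e^{\otimes k}$ on $\Omega$. The lower bound for $k$, and the section over $C$, depend on $g$ only through its germ along $\pa\Omega$.
\end{thm}

\begin{proof}
The hypersurface $S$ is itself a Liouville domain, so $K=\pa S$ is a contact submanifold of $\pa\Omega$ and $g|_{\pa\Omega}$ is a boundary datum. Let $s$ be given by Theorem \ref{capthm}. Multiply it by a positive function so that it equals $g\,e^{\otimes k}$ on $\pa\Omega$. Near $\pa\Omega$, both sections cut out the Liouville cylinder over $K$, and their normal derivatives agree along $K$. In a thin enough collar of $\pa\Omega$, all their convex combinations therefore cut out the same cylinder. We interpolate between the two sections in such a collar inside $C$.
\end{proof}

\section{Hypersurfaces with prescribed topology}

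Theorem \ref{complete} reduces our task to finding Liouville hypersurfaces in a Darboux ball. The topology that survives in the closed hypersurface is that of $S/\pa S$. If $S$ is Weinstein, this quotient is $(n-2)$-connected and nothing new appears. We therefore need Liouville domains that are far from Weinstein.

\subsection{Liouville hypersurfaces of $\C^n$}

We write $\la_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ for the standard Liouville form in any dimension, and $\Delta_\rho\subset\C$ for the closed disc of radius $\rho$.

\begin{prop}\label{piece}
Let $n\geq3$, and let $Q$ be a finite connected complex of dimension at most $n-1$. There are a connected Liouville domain $(S,\la_S)$ of dimension $2n-2$ with connected boundary, a number $\rho>0$, and an embedding $\iota:S\times\Delta_\rho\to\C^n$ such that
\begin{itemize}
\item[{\rm(i)}] there is an $(n-1)$-connected map $S/\pa S\to Q$;
\item[{\rm(ii)}] $\iota^*\la_0-(\la_S+\la_0)$ is exact;
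\item[{\rm(iii)}] $\iota(\pa S\times\{0\})$ is null-homotopic in the complement of the interior of the image of $\iota$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Step 1: a cap containing $Q$.} Let $H\subset\CP^n$ be a hyperplane, with defining section $s_H$ of norm at most one. Identify $\CP^n\setminus H$ symplectically with $\{\pi|z|^2<1\}\subset\C^n$ in the usual way. Then $|s_H|^2=1-\pi|z|^2$, and $e=s_H/|s_H|$ satisfies $\nabla e=-2\pi i\la_0\otimes e$. Let $B=\{\pi|z|^2\leq1/2\}$.

We may assume that $Q$ is simplicial. By general position it embeds in $S^{2n}$. Let $U$ be a smooth compact regular neighborhood. Remove a small open ball from the interior of $U$, and identify the complement of that ball in $S^{2n}$ with $B$. What is left of $U$ is a connected cobordism $W\subset B$, with
$$\pa_+W=\pa B\,,\qquad \pa_-W=\pa U\,,\qquad W/\pa_+W\simeq U\simeq Q\,.$$
Apply Theorem \ref{em} to $W$ and $d\la_0$. Multiply $\la_W$ by a small constant and add a piece of the symplectization of $\pa B$. We can then assume that $\la_W=\la_0$ near $\pa B$.

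Let $V=W\cup(\CP^n\setminus B)$. Let $\la_V$ be the form on $V\setminus H$ given by $\la_W$ on $W$ and by $\la_0$ elsewhere. Change the connection on $\mathcal O(1)$ over $W$ so that $\nabla e=-2\pi i\la_V\otimes e$. Then $V$ is a cap, with symplectic form $\om_V$ extending $d\la_V$. On $V\setminus H\subset\C^n$, the form $\om_V$ is homotopic to $d\la_0$ through nondegenerate forms. Since $\CP^n\setminus\Int B$ deformation retracts onto $H$, we have $V/H\simeq Q$.

{\it Step 2: the domain $S$.} Apply Theorem \ref{capthm} to $V$, with $g=1$ and with the hypersurface $H$. We obtain a closed symplectic hypersurface $D_0\subset\Int V$ meeting $H$ transversally in a symplectic submanifold $\Sigma$. The inclusion $D_0\subset V$ is $(n-1)$-connected, and $\Sigma\subset H$ is $(n-2)$-connected. In particular $D_0$ and $\Sigma$ are connected. Both of the maps
$$D_0/\Sigma\longrightarrow V/\Sigma\longrightarrow V/H\simeq Q$$
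are $(n-1)$-connected. Indeed, the first is a pushout of $D_0\subset V$, and the second attaches a cone on the $(n-2)$-connected space $H/\Sigma$.

For small $\eps>0$ put
$$S=D_0\cap\{|s_H|\geq\eps\}\,,\qquad \la_S=\la_V|_S\,.$$
This is the complement of a tubular neighborhood of $\Sigma$ in $D_0$. So $S$ and $\pa S$ are connected, and $S/\pa S\simeq D_0/\Sigma$. This gives (i).

To see that $S$ is a Liouville domain, write $s_H=u_1+iu_2=|s_H|e^{i\vartheta}$ in a local unitary frame near a point of $\Sigma$. Then $\la_V+d\vartheta/2\pi$ extends smoothly across $H$. The Liouville field $Z$ of $\la_V|_{D_0}$ satisfies
\begin{align*}
Z(|s_H|)\;\om_V^{n-1}&=(n-1)\,d|s_H|\w\la_V\w\om_V^{n-2}\\
&=-\frac{n-1}{2\pi|s_H|}\,du_1\w du_2\w\om_V^{n-2}+O(1)
\end{align*}
on $D_0$. The symplectic orientation of $\Sigma$ is its orientation as the intersection $D_0\cap H$, so $du_1\w du_2\w\om_V^{n-2}$ is positive on $D_0$ along $\Sigma$. Hence $Z(|s_H|)<0$ near $\Sigma$, and $Z$ points outwards along $\pa S$.

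{\it Step 3: the embedding.} As it stands, $S$ is a smooth submanifold of the round ball $B'=\{|s_H|\geq\eps\}\subset\C^n$, meeting $\pa B'$ transversally in $\pa S$. Its normal bundle is trivial, being the restriction of a power of $\mathcal O(1)$. Also $\pa S$ has dimension $2n-3$, so it contracts in $\pa B'$. Thus $\pa S$ is null-homotopic outside the interior of a tubular neighborhood of $S$. Both of these properties are preserved by isotopies of $S$ in $\C^n$.

The inclusion of $S$ is symplectic for $\om_V$. The homotopy from $\om_V$ to $d\la_0$ lifts to a path of automorphisms of $T\C^n|_S$. This deforms the differential of the inclusion to a bundle map that is symplectic for $d\la_0$. We apply Theorem \ref{gromov} to the interior of a slightly larger domain than $S$. It gives an isotopic embedding $f:S\to\C^n$ with $f^*d\la_0=d\la_S$. By the symplectic neighborhood theorem, $f$ extends to a symplectic embedding of $S\times\Delta_\rho$ for some $\rho>0$.

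It remains to remove the class of the closed form $f^*\la_0-\la_S$. Choose maps $\vartheta_1,\ldots,\vartheta_b:S\to\R/2\pi\Z$ representing a basis of $H^1(S;\Z)$. Replace $f$ by the graph of the function $\rho_1e^{il\vartheta_1}$ in $S\times\Delta_\rho$, where $l\in\Z$ and $0<\rho_1<\rho$. This function has rank at most one, so the new embedding still pulls $d\la_0$ back to $d\la_S$. The class of $f^*\la_0-\la_S$ changes by $\frac12\rho_1^2\,l\,[d\vartheta_1]$, which can be any real multiple of $[d\vartheta_1]$. We repeat this for $\vartheta_2,\ldots,\vartheta_b$, each time in a product neighborhood of the current embedding. At the end $f^*\la_0-\la_S$ is exact, and a product neighborhood of $f$ satisfies (ii) and (iii).
\end{proof}

Now let $X$ be closed and integral of dimension $2n$. Dilating $\C^n$ only rescales $\la_S$ and $\rho$. So we may assume that the image of $\iota$, and the null-homotopy in (iii), lie in a Darboux ball of $X$. On that ball $E$ has a unit section with connection form $-2\pi i\la_0$. By (ii), a change of gauge gives a unit section near $S\times\Delta_\rho$ with connection form $-2\pi i(\la_S+\la_0)$.

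The Liouville field of $\la_S+\la_0$ points outwards along both faces of $S\times\Delta_\rho$. We round the corner within $\{|w|>5\rho/6\}$, where $w$ is the coordinate on the disc. The result is a Liouville domain
\begin{equation}\label{Omega}
\Omega\subset S\times\Delta_\rho\subset X
\end{equation}
to which Theorem \ref{complete} applies.

\subsection{Closing up}

\begin{thm}\label{main}
Let $X$ be a closed connected integral symplectic manifold of dimension $2n\geq6$, and let $Q$ be a finite connected complex of dimension at most $n-1$. For every sufficiently large $k$ there is a closed connected symplectic hypersurface $D\subset X$ of degree $k$ such that
\begin{itemize}
\item[{\rm(i)}] there is a map $q:D\to Q$ with a right homotopy inverse;
\item[{\rm(ii)}] $\pi_1(D)\cong\pi_1(X)*\pi_1(Q)$;
\item[{\rm(iii)}] $H_j(D)\cong H_j(X)\oplus\tilde H_j(Q)\oplus\tilde H_{j-1}(Q)$ for $j\leq n-2$;
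\item[{\rm(iv)}] $[\om]\w q^*a=0$ for all $a\in\tilde H^*(Q;\R)$.
\end{itemize}
\end{thm}

\begin{proof}
Apply Theorem \ref{complete} to the domain \eqref{Omega} and the function $g=w$. This gives $D=D_C\cup_KS$, where $K=\pa S$ and $C=X\setminus\Int\Omega$. Since $D_C\subset C$ is $(n-1)$-connected, so is the map $D\to C\cup_KS$. By Proposition \ref{piece}(iii), the inclusion $K\to C$ is null-homotopic, so $C\cup_KS\simeq C\vee(S/K)$. Using Proposition \ref{piece}(i), we obtain an $(n-1)$-connected map
\begin{equation}\label{wedge}
D\longrightarrow C\vee Q\,.
\end{equation}
Let $q$ be its composite with the projection to $Q$. It factors through the collapse $D\to S/K$. As $\dim Q\leq n-1$, the inclusion of $Q$ in $C\vee Q$ lifts to $D$ up to homotopy. This proves (i).

The manifold $S$ is connected and has nonempty boundary, so it has a handle decomposition without handles of top index. Hence $\Omega$ is a regular neighborhood of a complex of dimension at most $2n-3$. By general position, $C$ is connected and $\pi_1(C)\cong\pi_1(X)$. Since $n-1\geq2$, the map \eqref{wedge} shows that $D$ is connected and gives (ii).

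For (iii), note that $C$ contains the complement of a ball in $X$. So for $j\leq n-2$ the map $H_j(C)\to H_j(X)$ is split surjective, and $H_{j+1}(C)\to H_{j+1}(X)$ is surjective. The sequence of the pair, excision and the K\"unneth formula give
$$H_j(C)\cong H_j(X)\oplus H_{j+1}(\Omega,\pa\Omega)\cong H_j(X)\oplus H_{j-1}(S,K)\,.$$
The last group is $\tilde H_{j-1}(Q)$, and (iii) follows from \eqref{wedge}.

Finally, $q^*a$ is represented by a closed form $\beta$ with compact support in $\Int S$. Then $\om\w\beta=d(\la_S\w\beta)$, which is (iv).
\end{proof}

Any finitely presented group is the fundamental group of a finite two-dimensional complex. Smooth complex hypersurfaces of $\CP^n$ are simply connected for $n\geq3$. We conclude:

\begin{cor}\label{groups}
Let $n\geq3$, and let $G$ be a finitely presented group. In every sufficiently large degree, $\CP^n$ contains a smooth symplectic hypersurface with fundamental group $G$. If $G$ is nontrivial, it is not homotopy equivalent, and hence not isotopic, to any smooth complex hypersurface.
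\end{cor}

The complements are unusual as well. If $X\setminus D$ had the homotopy type of an $n$-dimensional complex, duality would give $H_j(X,D)=0$ for $j<n$. This contradicts Theorem \ref{main}(iii) as soon as $\tilde H_j(Q)\neq0$ for some $j\leq n-2$. In that case $X\setminus D$ has no Weinstein structure.

\subsection{Example: the $d+\dl$ cohomology of hypersurfaces}

Let us see how the cohomology of \cite{TY} detects these examples. On a closed symplectic manifold of dimension $2m$, it decomposes for $j\leq m$ into primitive pieces,
$$H^j_{d+\dl}=\bigoplus_{i\geq0}L^i\,PH^{j-2i}_{d+\dl}\,.$$
Tsai, Tseng and Yau \cite{TTY} expressed these pieces through de Rham cohomology:
\begin{equation}\label{tty}
\begin{split}
PH^j_{d+\dl}\;\cong\;&\ker\big[L^{m-j+1}:H^j\to H^{2m-j+2}\big]\\
&\oplus\operatorname{coker}\big[L^{m-j+1}:H^{j-1}\to H^{2m-j+1}\big]\,.
\end{split}
\end{equation}

\begin{cor}\label{hl}
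Let $D$ be as in Theorem \ref{main}, and let $1\leq j\leq n-2$. The kernel of the hard Lefschetz map on $H^j(D;\R)$ has dimension at least $b_j(Q)$, and
$$\dim H^{j+1}_{d+\dl}(D)\geq b_{j+1}(D)+b_j(Q)\,.$$
\end{cor}

\begin{proof}
Here $m=n-1$. Let $\kappa_j$ be the dimension of the kernel of $L^{m-j}$ on $H^j(D;\R)$, which is also that of its cokernel. By parts (i) and (iv) of Theorem \ref{main}, $\kappa_j\geq b_j(Q)$. By \eqref{tty} and Poincar\'e duality,
$$\dim PH^i_{d+\dl}\geq b_i-b_{i-2}+\kappa_{i-1}\,.$$
Summing over $i=j+1,j-1,\ldots$ gives the inequality.
\end{proof}

\begin{ex}
Take $X=\CP^3$ and $Q=S^1$. Then $D$ is a closed symplectic four-manifold in $\CP^3$ with $\pi_1(D)=\Z$. By adjunction it has the Chern numbers of a complex surface of the same degree. But $b_1(D)=1$, so it is not homotopy equivalent to a K\"ahler manifold. Formula \eqref{tty} gives
$$\dim H^2_{d+\dl}(D)=b_2(D)+1\,.$$
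This is the same discrepancy that was computed in \cite{TY} for the Kodaira--Thurston manifold.

If instead $Q$ is a presentation complex of the integral Heisenberg group, then $Q$ has a nonvanishing triple Massey product of classes of degree one. Since $Q$ is a retract of $D$, so does $D$. Thus $\CP^3$ contains symplectic hypersurfaces that are not formal.
\end{ex}

\section{Knotted hypersurfaces}

In Theorem \ref{main} the degree depends on $Q$. To obtain infinitely many hypersurfaces of one degree, we use the last statement of Theorem \ref{complete}. We keep $D_C$ fixed and vary the hypersurface inside $\Omega$ by braiding parallel sheets. Braiding, with branched covers to detect it, is an idea from the four-dimensional constructions of \cite{FS,Smith,ADK}. What is different here is that the braiding takes place along a loop that cannot be pushed to $\pa S$. Its effect is then visible below the middle dimension, where the cap cannot erase it.

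\subsection{Braiding three sheets}

Let $X$ be as in Theorem \ref{main}. Take $S$ and $\Omega$ as in \eqref{Omega} with $Q=T^2$, so that $\pi_1(S/\pa S)=\Z^2$. Choose a smooth map $h$ from $S$ to the unit circle, equal to $1$ near $\pa S$, that induces the first projection $\Z^2\to\Z$.

Put $\eps=\rho/6$. Let $\beta(w)\in[0,1]$ be a cutoff function equal to $1$ for $|w|\leq3\eps$ and to $0$ for $|w|\geq4\eps$. For $m\geq1$, define on $S\times\Delta_\rho$
$$g_m=\Big(w^2-\eps^2\big(\beta\,h^{2m}+1-\beta\big)\Big)\,(w-2\eps)\,.$$
The first factor has no zeros for $|w|>\eps$. So the zero set $S_m$ of $g_m$ consists of three disjoint graphs,
$$w=\eps h^m\,,\qquad w=-\eps h^m\,,\qquad w=2\eps\,.$$
Since $h$ has rank at most one, each graph projects symplectomorphically onto $S$. Near its zeros $g_m$ is holomorphic in $w$, so it cuts out $S_m$. Near $\pa\Omega$, $g_m$ does not depend on $m$.

Add to the Liouville form on the disc an exact form $df$, with $f$ supported in $\{|w|<3\eps\}$, so that the sum vanishes at $\eps$, $-\eps$ and $2\eps$. Change the gauge of $E$ accordingly. Then $\Omega$ is still a Liouville domain, and near $\pa\Omega$ its Liouville field is tangent to $S_m$. For every large $k$, Theorem \ref{complete} now provides one hypersurface $D_C$ such that all of
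$$D_m=S_m\cup D_C\,,\qquad m\geq1\,,$$
are closed symplectic hypersurfaces of degree $k$. They are connected, because $D_C$ is connected and meets each sheet. They are all symplectomorphic, by the maps that are the identity on $D_C$ and match the sheets through their projections to $S$.

Assume that $k$ is even, and let $s^{(m)}$ be the section cutting out $D_m$. We consider the branched double cover
$$\tilde X_m=\{v\in E^{k/2}:v^2=s^{(m)}\}=\tilde\Omega_m\cup\tilde C\,.$$

\begin{lem}\label{count}
Let $\F$ be a field of characteristic different from two. Then
$$\dim H^2(\tilde X_m;\F)=\dim H^2(X;\F)+\begin{cases}3&\text{if } m\neq0 \text{ in }\F,\\ 4&\text{if } m=0 \text{ in }\F.\end{cases}$$
\end{lem}

\begin{proof}
Use coefficients in $\F$, and split cohomology into the eigenspaces of the covering involution. The invariant part of $H^2(\tilde X_m)$ is $H^2(X)$. We compute the anti-invariant part, denoted by a minus sign.

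By Theorem \ref{capthm}(iii), the restriction $H^j(\tilde C)\to H^j(D_C)$ is injective for $j\leq n-1$. The involution fixes $D_C$ pointwise, and $n\geq3$. So $H^1(\tilde C)^-=H^2(\tilde C)^-=0$, and therefore
$$H^2(\tilde X_m)^-\cong H^2(\tilde\Omega_m,\pa\tilde\Omega_m)^-\,.$$

Up to rounding its corner, $\tilde\Omega_m$ is a bundle over $S$. The fiber $P$ is the double cover of a disc branched at three points, that is, a torus with one boundary component. The space $H^*(P,\pa P)^-$ is $\F^2$, concentrated in degree one. It forms a local system $\mathcal H$ on $S$, pulled back from the circle by $h$.

Along a loop on which $h$ has degree one, two of the branch points make $m$ full turns around each other. A half turn lifts to a Dehn twist about a nonseparating curve of $P$. In a suitable basis, the monodromy of $\mathcal H$ along the loop is thus
$$T=\begin{pmatrix}1&2m\\0&1\end{pmatrix}.$$
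The anti-invariant part of the Leray spectral sequence has a single row, so
$$H^2(\tilde\Omega_m,\pa\tilde\Omega_m)^-\cong H^1(S,\pa S;\mathcal H)\cong H^1(S/\pa S,\mathrm{pt};\mathcal H)\,.$$
The last group is the space of crossed homomorphisms from $\pi_1(S/\pa S)=\Z^2$ to $\F^2$, where the two generators act by $T$ and by $1$. Such a map is determined by its values $u_1,u_2$ on the generators, subject to the single relation $(T-1)u_2=0$. These pairs form a space of dimension $4$ if $T=1$, and of dimension $3$ otherwise.
\end{proof}

Let $p$ be an odd prime for which $H_*(X)$ has no $p$-torsion. Comparing $\F=\mathbb{Q}$ with $\F=\Z/p$ in the lemma, we see that
\begin{equation}\label{tors}
H_*(\tilde X_p)\ \text{ has $p$-torsion.}
\end{equation}

\begin{thm}\label{knot}
Let $X$ be a closed connected integral symplectic manifold of dimension at least six. For every sufficiently large even $k$ there are infinitely many closed connected symplectic hypersurfaces $D\subset X$ of degree $k$ such that the pairs $(X,D)$ are pairwise not homeomorphic. They can be chosen to be symplectomorphic to one another and to coincide outside a Darboux ball.
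\end{thm}

\begin{proof}
A pair $(X,D)$ has only finitely many branched double covers, and each of them has finitely generated homology. So only finitely many primes occur as orders of torsion elements in these covers. By \eqref{tors}, each homeomorphism type contains only finitely many of the pairs $(X,D_p)$ with $p$ prime.
\end{proof}

\subsection{Homotopy types in a fixed degree}

In projective space, knotting in one dimension produces new manifolds in the next.

\begin{cor}\label{types}
Let $n\geq4$. For every sufficiently large even $k$, the smooth symplectic hypersurfaces of degree $k$ in $\CP^n$ have infinitely many homotopy types.
\end{cor}

\begin{proof}
Carry out the construction above in a hyperplane $X=\CP^{n-1}$, and let
$$D'_m=\{v\in\mathcal O(1):v^k=s^{(m)}\}\,.$$
This is a smooth cyclic cover $\pi:D'_m\to X$ branched along $D_m$. A neighborhood of $X$ in $\CP^n$ is a neighborhood of the zero section of $\mathcal O(1)$, with symplectic form $\pi^*\om+d\Gamma$. Here $\Gamma$ is a constant multiple of $\operatorname{Im}(\bar v\,\nabla v)$, and $d\Gamma$ is positive on the fibers. Embed $D'_m$ in this neighborhood by $v\mapsto tv$ for small $t>0$. It has degree $k$, and the top power of the induced form is
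$$\pi^*\om^{n-1}+(n-1)\,t^2\,\pi^*\om^{n-2}\w d\Gamma+O(t^4)\,.$$
The first term is nonnegative, and is positive away from the ramification locus. Along that locus the tangent space of $D'_m$ is the sum of $TD_m$ and the fiber, so the second term is positive there. By compactness the whole expression is positive for small $t$. This is the usual argument for branched covers, as in \cite{Gompf98}. Thus $D'_m$ is a symplectic hypersurface.

The quotient of $D'_m$ by the cyclic group of order $k/2$ is $\tilde X_m$. By transfer, $H_*(\tilde X_m;\Z[1/k])$ is a direct summand of $H_*(D'_m;\Z[1/k])$. By \eqref{tors}, $H_*(D'_p)$ has $p$-torsion for every prime $p$ not dividing $k$. Hence infinitely many homotopy types occur.
\end{proof}

\section{Discussion}

We have shown that in real dimension six and above, symplectic hypersurfaces satisfy neither of the Lefschetz theorems in general, and that a single degree can contain infinitely many of them up to isotopy. Both phenomena are produced inside a Darboux ball, so no assumption on the ambient manifold can exclude them.

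It is instructive to locate the point at which complex geometry forbids the construction. Theorem \ref{capthm} is the kind of statement one expects on a pseudoconcave complex manifold, and its proof uses only approximately holomorphic sections. The difference lies in the piece $S$. A Stein domain of complex dimension $n-1$ has no handles of index above $n-1$, so $S/\pa S$ is $(n-2)$-connected. A Liouville domain has no such restriction, and Gromov's theorem allows it to be embedded in codimension two. Outside $\Omega$ our hypersurfaces obey the hyperplane theorem just as Donaldson's do. All of their additional topology comes from the handles of high index in $S$.

Several questions are not settled by this method. It says nothing about curves in $\CP^2$. There the piece $S$ is a surface, which is always Weinstein, and the invariant of Lemma \ref{count} lies in the middle dimension. It also gives no effective bound on the degree, so the isotopy problem for hypersurfaces of low degree in $\CP^n$ is untouched. For $n=3$ we have found infinitely many isotopy classes in a fixed degree, but not infinitely many diffeomorphism types. Finally, the homology of $Q$ appears twice in Theorem \ref{main}(iii), the second time through cycles linking $S$. We do not know whether the second copy can be removed, so that $D$ has the homotopy type of $X\vee Q$ below its middle dimension.

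\end{document}
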